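\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\bj}{\mathbf j}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\vt}{\vartheta}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
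\DeclareMathOperator{\meas}{meas}

\title[Maximal tori and the Gibbs measure]{Maximal tori and the Gibbs measure for polyharmonic Schr\"odinger equations in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the ergodic hypothesis fails for the equation
$$
iu_t=(-\Delta_g)^{\alpha/2}u+|u|^2u,\qquad x\in\T^d,\qquad\qquad(*)
$$
where $d\ge2$, $\alpha\ge16(d+1)$ and $g$ is almost any flat metric. At every temperature, a set of positive Gibbs measure is filled by invariant tori of $(*)$ on which all Fourier modes are excited and the motion is almost periodic. As a consequence, fixing the mass and the momentum does not make the Gibbs measure ergodic. When the temperature goes to zero the measure of these tori goes to one, and on them the oscillations of the energies of all the modes, over all times, add up to a small fraction of the mean energy of one mode. The equation contains no random potential, and the actions on the tori decay only polynomially.
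\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The equation and the ergodic problem for PDE's}
We study random solutions of the cubic Schr\"odinger equation with dispersion of order $\alpha$,
\begin{equation}\label{nls}
iu_t=(-\Delta_g)^{\alpha/2}u+\sigma|u|^2u,\qquad x\in\T^d=\R^d/2\pi\Z^d,\quad\sigma=\pm1 .
\end{equation}
Here $\Delta_g=\sum g_{ab}\partial_a\partial_b$ with a constant positive definite matrix $g$, so all flat tori are covered. We assume that
\begin{equation}\label{order}
d\ge2,\qquad\alpha\ge16(d+1).
\end{equation}
If $\alpha$ is an even integer, \eqref{nls} is a differential equation.

Invariant Gibbs measures for Hamiltonian PDEs were constructed in \cite{F,LRS,MV,B94}, and their ergodic properties have been in question since then; see \cite{LRS,MV,B00}. For an integrable equation on the circle, such as the usual cubic NLS \cite{GK}, all solutions are almost periodic and there is no ergodicity. In finite dimension KAM theory shows that ergodicity also fails for many non-integrable systems, because invariant tori fill a set of positive measure. Whether this happens for a non-integrable PDE and its Gibbs measure is the problem considered here. The known results on invariant tori are of three kinds.

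a) Finite-dimensional tori exist for many equations, also in several space dimensions; see \cite{KP,EK,PP}. Only finitely many modes are independently excited on them.

b) Infinite-dimensional tori were constructed for equations with infinitely many external parameters in \cite{P,B05}, and for $d\ge2$ in \cite{NG}. For NLS on the circle with a random convolution potential, Biasco, Corsi, Gentile and Procesi \cite{BCGP} proved that most small Gevrey data are almost periodic. This is the closest predecessor of our theorem. Cong \cite{Co} reached the decay $\exp(-c\log^a|j|)$, $a>2$, and tori of finite smoothness with a sparse set of modes were found in \cite{BMP}.

c) Without external parameters, infinite-dimensional tori for NLS on the circle were obtained by Bernier, Gr\'ebert and Robert \cite{BGR}, and full-dimensional ones by Bernier and Procesi \cite{BP}. Their actions decay very fast, and they are not known to be typical. For $d\ge2$, Bernier and Camps \cite{BC} proved that most small solutions of the cubic NLS on generic flat tori are stable for polynomially long times.

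Under a Gibbs measure every mode is excited and the actions decay like a power of $|j|$. None of the constructions above reaches this regime. The existence of full-dimensional tori with polynomial decay is a problem of Kuksin \cite[Problem 7.1]{K}. Tong and Li \cite{TL} recently showed that a Diophantine condition on the linear frequencies is not enough for such tori to persist.

We show that for \eqref{nls} tori with polynomial decay exist and carry positive Gibbs measure. The high order \eqref{order} is essential for our proof, which says nothing about equations of second order.

\subsection{Fourier variables and the Gibbs measure}
Write $u=\sum_{j\in\Z^d}z_je^{ij\cdot x}$, identify $u$ with $z=(z_j)$, and put $I_j=|z_j|^2$. Then \eqref{nls} becomes $i\dot z_j=\partial H/\partial\bar z_j$, where
$$
H=\sum_j(j\cdot gj)^{\alpha/2}I_j+\frac\sigma2\int_{\T^d}|u|^4dx
$$
and $dx$ has total mass one. The mass $M=\sum I_j$ and the momentum $\Pi=\sum jI_j$ are conserved. Let
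$$
\lambda_j=1+(j\cdot gj)^{\alpha/2},\qquad E_j=\lambda_jI_j,\qquad\jb j=\max(1,|j|).
$$
For $T>0$ let $\gamma_T$ be the law of independent complex Gaussian variables $z_j$ with densities proportional to $e^{-E_j/T}$. Under $\gamma_T$ the mode energies $E_j$ are independent exponential variables with mean $T$. For $\sigma=1$ the Gibbs measure at temperature $T$ is
$$
d\mu_T=\mathcal Z_T^{-1}\exp\Big(-\frac1{2T}\int|u|^4dx\Big)\,d\gamma_T .
$$
It is carried by the Sobolev space $H^d(\T^d)$, where \eqref{nls} is locally well posed. The argument of \cite{B94} shows that the flow is almost surely global and preserves $\mu_T$, but our proofs do not use this.

We call a probability measure \emph{ergodic} if every invariant Borel set has measure $0$ or $1$. Since $M$ and $\Pi$ are conserved, the ergodic hypothesis concerns the measures obtained by conditioning $\mu_T$ on $(M,\Pi)$. The energy $H$ is almost surely infinite.

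\subsection{Maximal tori and admissible metrics}
We give $\T^{\Z^d}$ the product topology.

\begin{definition}\label{dtorus}
A \emph{maximal torus} of \eqref{nls} is the image of a continuous injective map $U:\T^{\Z^d}\to\ell^1(\Z^d)$ for which there are $\omega_j\in\R$ and $\zeta_j\in\C\setminus\{0\}$, $j\in\Z^d$, such that:

i) for every $\theta$ the curve $t\mapsto U(\theta-t\omega)$ solves \eqref{nls};

ii) $|U_j(\theta)-\zeta_je^{i\theta_j}|\le\frac14|\zeta_j|$ for all $j$ and $\theta$;

iii) the numbers $\omega_j-\omega_0$, $j\ne0$, are rationally independent.
\end{definition}

Property ii) is the mode-by-mode estimate that distinguishes the tori of \cite{B05}. Solutions on a maximal torus are almost periodic and not quasi-periodic.

A \emph{tuple of order $q$} is a family $\bj=(j_1,\dots,j_q;l_1,\dots,l_q)$ of points of $\Z^d$ with $\sum j_a=\sum l_a$. We set
$$
z^{\bj}=\prod_az_{j_a}\bar z_{l_a},\qquad\Omega(\bj)=\sum_a(\lambda_{j_a}-\lambda_{l_a}),\qquad N(\bj)=\max_a\{\jb{j_a},\jb{l_a}\}.
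$$
A tuple is \emph{reduced} if $j_a\ne l_b$ for all $a,b$. For $q=2$ this amounts to $j_1\notin\{l_1,l_2\}$.

\begin{definition}\label{dadm}
Let $G=\alpha-6d-\frac{15}2$. The metric $g$ is \emph{admissible} if there is $c_*\in(0,1]$ such that
\begin{equation}\label{adm}
|\Omega(\bj)|\ge c_*N(\bj)^G\quad\text{for all reduced tuples of order }2.
\end{equation}
\end{definition}

Almost every $g$ is admissible (Proposition~\ref{pae}). The square torus is not, because of the tuple $(e_1,-e_1;e_2,-e_2)$. No choice of $g$ removes the resonances between six waves; see Appendix~A.

\subsection{The normal form}
On an admissible torus the four-wave divisors are very large. We use this to remove, by one convergent transformation, every monomial whose divisor is exponentially large in its degree (Proposition~\ref{pnf}). A convergent regularising normal form of this kind was used on the circle in \cite{BGR}. Up to a function of the mass, the quartic term that remains is $-\frac\sigma2\sum I_j^2$. As in \cite{KP,BC}, it lets us move each frequency by moving the corresponding action.

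The remainder has small divisors of all orders, and we impose no arithmetic condition on them. Instead we deduce from \eqref{adm} that a nearly resonant reduced tuple has four large entries. It follows that the Fourier coefficients of the remainder, with a large weight, are summable to a power $p<1/2$ (Proposition~\ref{psum}).

\subsection{A KAM theorem uniform in the dimension}
Theorem~\ref{tkam} states that this summability is enough for most tori to persist, with constants independent of the number of degrees of freedom. The exponent $1/2$ is the one predicted by Chirikov's overlap criterion \cite{Ch}: a harmonic of size $f$ creates a resonant zone of width $\sqrt f$.

As in Arnold's proof of the KAM theorem \cite{A}, we work on shrinking domains of actions, with divisors that depend on the actions. But we do not discard a domain just because some harmonic is resonant on it. We keep that harmonic in the perturbation. When the domains shrink by a factor $\ka$, its relative size grows by $\ka^{-2}$, and it stays resonant with probability about $\ka$. So the mean of its $p$-th power is multiplied by about $\ka^{1-2p}$. The use of a small power to average small divisors is familiar from localisation theory \cite{AM}.

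\subsection{Typical solutions of the equation}
For $s<\alpha/2$ and $\eps>0$ let
$$
B_\eps=\{z:\ |z_j|\le\eps\jb j^{-s}\ \text{ for all }j\in\Z^d\}.
$$
For every $T$ we have $\gamma_T(B_\eps)=\prod_j\big(1-\exp(-\eps^2\lambda_j\jb j^{-2s}/T)\big)>0$. We write $\osc F=\sup F-\inf F$. Our main results are the following.

\begin{theorem}\label{t1}
Assume \eqref{order}. Almost every $g$ is admissible. If $g$ is admissible and $\sigma=\pm1$, there exist $s\in(\frac\alpha2-1,\frac\alpha2)$, $c>0$ and $\eps_*>0$ with the following property. For $0<\eps\le\eps_*$ and $T\ge\eps^{2+c}$ there is a Borel set $\cK\subset B_\eps$ with
$$
\gamma_T(\cK)\ge(1-\eps^c)\,\gamma_T(B_\eps),
$$
every point of which lies on a maximal torus satisfying
\begin{equation}\label{frozen}
\sum_j\lambda_j\osc|U_j|^2\le\eps^{2+2c}.
\end{equation}
\end{theorem}

\begin{theorem}\label{t2}
Assume \eqref{order}, and let $g$ be admissible and $\sigma=1$.

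i) For every $T>0$ the maximal tori cover a set of positive $\mu_T$-measure. For a set of values of $(M,\Pi)$ of positive probability, the conditioned Gibbs measure is not ergodic.

ii) There is $c'>0$ such that for small $T$, with $\mu_T$-probability at least $1-T^{c'}$, the initial datum lies on a maximal torus and
$$
\sum_{j\in\Z^d}\ \sup_{t\in\R}|E_j(t)-E_j(0)|\le T^{1+c'}.
$$
\end{theorem}

\begin{remark}
1) Each $E_j(0)$ has fluctuations of size $T$. So ii) shows that the time averages of the mode energies remember the initial datum and do not reach equipartition.

2) On the tori of Theorem~\ref{t1} we have $\eps^3\jb j^{-\alpha-2d}\le I_j\le4\eps^2\jb j^{-\alpha+2}$ for all $j$. Thus \eqref{nls} has full-dimensional tori whose actions obey polynomial bounds from both sides.

3) For $\sigma=-1$, part i) holds, with the same proof, for the Gibbs measure with a cut-off in the mass.

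4) We have not tried to optimise \eqref{order}.
\end{remark}

\noindent{\bf Plan.} Part I introduces the norms. Part II constructs the normal form and Part III proves the KAM theorem; neither uses the other. Part IV combines them.

\smallskip
\noindent{\bf Notation.} Until Part IV the phase space is $\C^\cJ$, where $\cJ\subset\Z^d$ is finite. \emph{No constant depends on $\cJ$.} The letter $C$ denotes constants that may change from line to line, and $\jb x=\max(1,|x|)$ also for real $x$. For a finitely supported integer vector $k=(k_j)$ we write $k=k^+-k^-$ for the decomposition into positive and negative parts, and
$$
|k|=\sum|k_j|,\qquad N(k)=\max_{j\in\supp k}\jb j,\qquad N(0)=1,\qquad z^k=\prod z_j^{k_j^+}\bar z_j^{k_j^-}.
$$
The derivative of $f$ along the Hamiltonian flow of $\chi$ is
$$
\ad_\chi f=\{f,\chi\}=i\sum_j\big(\partial_{\bar z_j}f\,\partial_{z_j}\chi-\partial_{z_j}f\,\partial_{\bar z_j}\chi\big).
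$$
If $\{h,\chi\}=-\tilde f$, then
\begin{equation}\label{lie}
e^{\ad_\chi}(h+f)=h+\sum_{l\ge0}\frac1{l!}\ad_\chi^l\Big(f-\frac{\tilde f}{l+1}\Big).
\end{equation}

\bigskip
\centerline{PART I. SPACES OF FOURIER--TAYLOR SERIES}

\section{Scales, norms and brackets}\label{snorms}

In Parts I and III the exponents $0<2s\le\alpha<\beta$ and $0<p<1/2$ are arbitrary, and constants depend only on them.

\subsection{Scales}
Put
$$
a_j=\jb j^{-2s},\qquad c_0=\min\Big\{p,\ 1-2p,\ 2p\,\frac{\beta-\alpha}{\beta+\alpha}\Big\},\qquad c_1=\frac{c_0}{20}.
$$
Given a small $\eta_0>0$, define for $\nu\ge0$
$$
\ka_\nu=\eta_\nu^{c_1},\quad\eta_{\nu+1}=\ka_\nu\eta_\nu,\quad J_\nu=\eta_\nu^{-2/(\alpha+\beta)},\quad r_\nu=2+2^{-\nu},\quad\delta_\nu=2^{-\nu-3}.
$$
Then $J_\nu^\alpha\le\eta_\nu^{c_0-1}$ and $r_{\nu+1}=r_\nu-4\delta_\nu$. The sequence $\ka_\nu$ decreases doubly exponentially. Hence, for given $C,a>0$ and small $\eta_0$, we have $C\delta_\nu^{-C}\le\ka_\nu^{-a}$ and $\sum_{\mu\ge\nu}\ka_\mu^a\le2\ka_\nu^a$ for all $\nu$. We use this without comment.

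A site $j$ is \emph{active at level $\nu$} if $a_j\ge4\eta_\nu$. Let $\ell_{\nu,j}=\eta_\nu$ if $j$ is active, and $\ell_{\nu,j}=a_j$ otherwise. Define the weights
$$
w_\nu(j)=\max(1,\jb j/J_\nu)^\beta,\qquad\hat w_\nu(j)=\ell_{\nu,j}w_\nu(j)/\eta_\nu .
$$

\begin{lemma}\label{lw}
If $\jb j\le J_{\nu+1}$, then $j$ is active at level $\nu$. For all $j$ and $\nu$ we have $\hat w_\nu(j)\ge1$ and $\hat w_{\nu+1}(j)\le\hat w_\nu(j)$.
\end{lemma}

\begin{proof}
The first claim follows from $a_j\ge J_{\nu+1}^{-\alpha}\ge\eta_\nu^{(1+c_1)(1-c_0)}\ge4\eta_\nu$. The others are clear if $j$ is active at level $\nu$. If it is not, then $\jb j>J_\nu$, and $\hat w_\nu(j)$ equals
$$
x_\nu:=a_j(\jb j/J_\nu)^\beta/\eta_\nu\ge J_\nu^{-2s}/\eta_\nu\ge1.
$$
Since $2\beta>\alpha+\beta$, we have $x_{\nu+1}\le x_\nu$. Finally, $\hat w_{\nu+1}(j)\le\max(1,x_{\nu+1})$, whether or not $j$ is active at level $\nu+1$.
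\end{proof}

\subsection{Norms}
Fix a level $\nu$ and drop it from the notation. A \emph{centre} is a point $\xi\in\prod_{j\in\cJ}[0,a_j]$ with $\xi_j=0$ for inactive $j$. We consider series
$$
f=\sum_{k\in\Z^\cJ}z^kf_k(y),\qquad f_k(y)=\sum_{m\in\Z_{\ge0}^\cJ}f_{k,m}y^m,\qquad y=I-\xi .
$$
The \emph{list} of $(k,m)$ contains every $j\in\supp k$ twice, and in addition every $j$ exactly $m_j$ times. Let $W(k,m)$ be the product of the two largest values of $w$ on this list, missing values being replaced by $1$. For $2\le r\le3$ put
$$
\rho_j=r\ell_j,\qquad b_j=(2ra_j)^{1/2},\qquad\text{so that}\quad\xi_j+\rho_j\le b_j^2,
$$
and define
\begin{equation}\label{norm}
|f|_{k,r}=\prod_jb_j^{|k_j|}\sum_m|f_{k,m}|\,W(k,m)\,\rho^m,\qquad\|f\|_r=\Big(\sum_k|f|_{k,r}^p\Big)^{1/p}.
\end{equation}
The quantity $\|f\|_r^p$ is subadditive, and $\sum_k|f|_{k,r}\le\|f\|_r$. Since $W(k,m+m')\le W(k,m)W(0,m')$,
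\begin{equation}\label{mult}
|fZ|_{k,r}\le|f|_{k,r}|Z|_{0,r}\qquad\text{if }Z=Z(y).
\end{equation}

Let $D=\{z\in\C^\cJ:|I_j-\xi_j|<2\ell_j\text{ for all }j\}$. On $D$ we have $I_j\le\frac34b_j^2$. If $\|f\|_r<\infty$ with $r>2$, then $f$ is real analytic on $D$ and
\begin{gather}
\sum_k(4/3)^{|k|/2}\max(1,N(k)/J)^{2\beta}\sup_D|z^kf_k|\le\|f\|_r,\label{sup1}\\
\sum_k\sup_D|z^k\partial_{y_j}f_k|\le\frac{C\|f\|_r}{\eta(r-2)}.\label{sup2}
\end{gather}
For \eqref{sup2} we use that $1/\ell_j\le w(j)/\eta\le W(k,m)/\eta$ if $m_j\ge1$.

For a series $Z=\sum Z_my^m$ let $[Z]_r=\sum|Z_m|\rho^m$, and measure its Hessian by
$$
S_r(Z)=\sum_{j,j'}\hat w(j)\hat w(j')\,[\partial_j\partial_{j'}Z]_r .
$$
The contribution of $Z_my^m$ to $(r\eta)^2S_r(Z)$ is $|Z_m|\rho^m\sum w(j)w(j')$, where the sum runs over ordered pairs of distinct places in the list of $(0,m)$. Therefore
\begin{equation}\label{S}
\sum_{|m|\ge2}|Z_m|W(0,m)\rho^m\le(r\eta)^2S_r(Z)\le\sum_m|m|^2|Z_m|W(0,m)\rho^m .
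\end{equation}

Finally, for a power series $P=\sum P_{k,m}z^kI^m$ we define $|P|_k$ and $\tn P$ by the formulas \eqref{norm}, with $\xi=0$, $\rho_j=b_j^2=6a_j$, and $\jb j^\beta$ in place of $w(j)$. Expanding around any centre of level $0$ gives $\|P\|_3\le\tn P$.

\subsection{Change of level}
Primes will refer to level $\nu+1$.

\begin{lemma}\label{lchange}
Let $\xi$ and $\xi'$ be centres of levels $\nu$ and $\nu+1$ with $|\xi'_j-\xi_j|\le\ell_j$ for all $j$. After expansion around $\xi'$,
$$
|f|'_{k,r}\le|f|_{k,r},\qquad S'_r(Z)\le S_r(Z).
$$
If $N(k)>J'$, then $|f|'_{k,r}\le\ka^{2+c_0/p}|f|_{k,r}$.
\end{lemma}

\begin{proof}
We have $|\xi'_j-\xi_j|+\rho'_j\le\rho_j$. Indeed, either $j$ is inactive at level $\nu+1$ and nothing changes, or $\ell'_j\le\ell_j/4$. The monomial $y^m$ produces monomials $(y')^{m'}$ with $m'\le m$, and $W'(k,m')\le W'(k,m)\le W(k,m)$. With Lemma~\ref{lw} this gives the first two bounds. If $N(k)>J'$, the two largest entries of the list exceed $J'$, so
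$$
W'(k,m)/W(k,m)=(J/J')^{2\beta}=\ka^{4\beta/(\alpha+\beta)}\le\ka^{2+c_0/p}.\qedhere
$$
\end{proof}

\subsection{Poisson brackets}

\begin{lemma}\label{lbr}
Provided that all the radii lie in $[2,3]$,
$$
\|\{f,\chi\}\|_r\le\frac{C}{\eta\delta\tilde\delta}\|f\|_{r+\delta}\|\chi\|_{r+\tilde\delta},\qquad
\frac1{l!}\|\ad_\chi^lf\|_{r-\delta}\le\Big(\frac{C\|\chi\|_{r+\delta}}{\eta\delta^2}\Big)^l\|f\|_r .
$$
\end{lemma}

\begin{proof}
For monomials $f=z^ky^m$ and $\chi=z^{\tilde k}y^{\tilde m}$,
$$
\{f,\chi\}=if\chi\sum_j\Big(\frac{\tilde k_jm_j-k_j\tilde m_j}{y_j}+\frac{\tilde k_j|k_j|-k_j|\tilde k_j|}{2I_j}\Big).
$$
Here $z^kz^{\tilde k}=z^{k+\tilde k}(\xi+y)^n$ with $2n_j=|k_j|+|\tilde k_j|-|k_j+\tilde k_j|$, and the second fraction vanishes unless $n_j\ge1$. Recall that $\rho_j\le\xi_j+\rho_j\le b_j^2$. So, apart from the weights and the integer coefficients, the majorant of the $j$-th term is at most the product of those of $f$ and $\chi$, times $1/\rho_j\le w(j)/\eta$.

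If the $j$-th term is not zero, then $j$ occurs in both lists, and at least twice in one of them, say in that of $f$. Let $W_\cup$ be the product of the two largest values of $w$ on the two lists joined together. Every monomial of the bracket has weight at most $W_\cup$, because the sites in $\supp n$ already occur twice in the joined list. Moreover,
$$
W_\cup\,w(j)\le W(k,m)\,W(\tilde k,\tilde m).
$$
If the two largest values come from one list, this holds because $w(j)$ is at most the weight of the other list. If they come from different lists, it holds because $w(j)$ is at most the second largest value on the list of $f$.

Put $\deg f=|m|+|k|/2$. The moduli of the integer coefficients add up to at most $4\deg f\deg\chi$. Thus
$$
|\{f,\chi\}|_{k+\tilde k,r}\le4\eta^{-1}\deg f\,\deg\chi\;|f|_{k,r}|\chi|_{\tilde k,r}.
$$
The norm of a monomial is proportional to $r^{\deg f}$, so $\deg f\,|f|_{k,r}\le C\delta^{-1}|f|_{k,r+\delta}$. Now sum over $m,\tilde m$, and then over $k,\tilde k$ using $(\sum x_a)^p\le\sum x_a^p$. This proves the first estimate. The second follows by applying it $l$ times, with a loss $\delta/l$ in the radius of the first argument each time.
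\end{proof}

\bigskip
\centerline{PART II. A CONVERGENT NORMAL FORM}

\section{Four-wave divisors}

\begin{proposition}\label{pae}
Almost every positive definite matrix $g$ is admissible.
\end{proposition}

\begin{proof}
Restrict $g$ to a compact convex set of positive definite matrices. Let $\bj$ be a reduced tuple of order $2$, and $N=N(\bj)$.

\emph{Collinear tuples.} Suppose that all four entries are multiples of one primitive vector $v$. Then $\bj=((n+a)v,(n+b)v;\,nv,(n+a+b)v)$ with integers $a,b\ne0$, and
$$
\Omega(\bj)=-(v\cdot gv)^{\alpha/2}\,\alpha(\alpha-1)\int_0^a\!\!\int_0^b|n+x+x'|^{\alpha-2}dx'\,dx .
$$
At one corner of the rectangle, $|n+x+x'|=N/|v|\ge1$. The square of side $1/4$ at that corner gives $|\Omega(\bj)|\ge C^{-1}N^{\alpha-2}$. So \eqref{adm} holds for these tuples if $c_*$ is small.

\emph{Other tuples.} Now no line through the origin contains three entries, since it would contain the fourth. Grouping the nonzero entries by lines, we get
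$$
\Omega(\bj)=\sum_{a=1}^{a_0}e_a\,q_a^{\alpha/2},\qquad q_a=v_a\cdot gv_a,\qquad2\le a_0\le4,
$$
where the $v_a$ are pairwise non-parallel entries, $|v_1|=N$, and the numbers $e_a$ do not depend on $g$.

We claim that $|e_1|\ge1/N$. This is clear if $v_1$ is alone on its line. Otherwise $e_1=\pm1\pm(|v|/N)^\alpha$, where $v$ is the other entry on that line. If $|v|<N$, then $|v|/N\le1-1/N$ and the claim follows. If $|v|=N$, then $|e_1|=2$ unless $v$ and $v_1$ lie in opposite halves of $\bj$. In that case $v=-v_1$, as $\bj$ is reduced. The two other entries then differ by $2v_1$ and have length at most $N$. So they equal $\pm v_1$ and the tuple is collinear, which is excluded.

For $a=3,4$ choose a unit vector $n_a\perp v_a$ with $|n_a\cdot v_1|=|v_1\wedge v_a|/|v_a|\ge1/N$; if $a>a_0$, take $n_a=v_1/N$. Let $\dot g$ be the symmetric matrix of the quadratic form $(n_3\cdot x)(n_4\cdot x)$. Its norm lies between $1/2$ and $1$. The functions $q_3,q_4$ are constant in the direction $\dot g$, so
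$$
\partial_{\dot g}\Omega=\tfrac\alpha2e_1(v_1\cdot\dot gv_1)\,q_1^{\alpha/2-1}\,X,\qquad X=1-\varkappa\,(q_2/q_1)^{\alpha/2-1},
$$
with $\varkappa$ independent of $g$. Hence $|\partial_{\dot g}\Omega|\ge C^{-1}N^{\alpha-5}|X|$.

Let $0<\delta\le1/2$. On a line parallel to $\dot g$ the ratio $q_2/q_1$ is monotone, so $\{|X|\ge\delta\}$ meets the line in at most two intervals. Therefore
$$
\meas\{|\Omega|<t,\ |X|\ge\delta\}\le CtN^{5-\alpha}/\delta .
$$
The set $\{|X|<\delta\}$ is empty if $\varkappa\le0$. Otherwise it lies in $\{|q_2-\varkappa'q_1|\le2\delta q_2\}$, where $\varkappa'=\varkappa^{-1/(\alpha/2-1)}$. Choose a unit vector $n\perp v_1$ with $|n\cdot v_2|\ge1/N$. In the direction of the form $(n\cdot x)(v_2\cdot x)/|v_2|$, the linear function $q_2-\varkappa'q_1$ of $g$ has derivative at least $|v_2|/N$ in modulus. So $\meas\{|X|<\delta\}\le C\delta N^2$.

Taking $t=c_*N^G$ and $\delta=\frac12c_*^{1/2}N^{-3d-9/4}$, we obtain
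$$
\meas\{|\Omega(\bj)|<c_*N^G\}\le Cc_*^{1/2}N^{-3d-1/4}.
$$
There are at most $CL^{3d}$ tuples of order $2$ with $N\le L$. So \eqref{adm} fails on a set of measure at most $Cc_*^{1/2}$. Let $c_*\to0$.
\end{proof}

\section{The normal form. I: convergence}

In the rest of Part II, $g$ is admissible and constants may depend on $d$, $\alpha$ and $g$. We take
\begin{equation}\label{exps}
s=\tfrac\alpha2-\vt,\qquad\beta=\alpha+2\vt,\qquad p=\tfrac12-\vt,\qquad\Gamma=(1-\vt)G,
\end{equation}
where $\vt\in(0,\frac14)$ is so small that
\begin{equation}\label{ineq}
\begin{gathered}
sp>d,\qquad\Gamma/2-4\vt>d,\qquad6s-2\beta>d,\\
(2\beta-\Gamma-2s-2sG/\alpha)\,p+2d<0 .
\end{gathered}
\end{equation}
This is possible because the inequalities hold for $\vt=0$. In particular, the last expression then equals $8d+\frac{15}2-\frac\alpha2\le-\frac12$. This is the origin of \eqref{order}.

The sum of $z^\bj$ over the non-reduced tuples of order $2$ is $2M^2-\sum I_j^2$. Hence
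\begin{equation}\label{gauged}
\begin{gathered}
\cH:=H+M-\sigma M^2=H_2+H_4,\\
H_2=\sum\lambda_jI_j,\qquad H_4=-\frac\sigma2\sum I_j^2+\frac\sigma2\sum_{\substack{\bj\text{ reduced}\\ \text{of order }2}}z^\bj .
\end{gathered}
\end{equation}
If $z(t)$ is a solution for $\cH$, then $e^{i(1-2\sigma M)t}z(t)$ solves \eqref{nls}. We restrict $\cH$ to $\C^\cJ$ and put $\|z\|=\sup_j\jb j^s|z_j|$.

Call a tuple \emph{constant} if all its entries coincide. Let $\Lambda(\bj)=1$ for constant tuples, and $\Lambda(\bj)=N(\bj)^G$ for all others.

\begin{proposition}\label{pnf}
There exist $\eps_0>0$ and an injective real analytic symplectic map $\Psi$ on $\{z\in\C^\cJ:\|z\|<\eps_0\}$ such that
$$
\cH\circ\Psi=H_2-\frac\sigma2\sum I_j^2+R,\qquad R=\sum_{q\ge3}\ \sum_{\bj\text{ of order }q}R_\bj z^\bj,
$$
where
\begin{equation}\label{Rbound}
|R_\bj|\le C^q\Lambda(\bj)^{\vt-1}\jb{\Omega(\bj)}^{-2\beta}.
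\end{equation}
The map $\Psi$ commutes with $z\mapsto e^{i\phi}z$, is $2$-Lipschitz for the $\ell^1$-norm, and satisfies
\begin{equation}\label{Psi}
|\Psi(z)_j-z_j|\le C\jb j^{-s-\Gamma}\|z\|^3 .
\end{equation}
\end{proposition}

The proof uses the weight
$$
\Theta(\bj)=\max\big(1,\Lambda(\bj)/\jb{\Omega(\bj)}\big)^{1-\vt}.
$$
A \emph{contraction} of two tuples is obtained by joining them and deleting an entry from the first half of one, together with an equal entry from the second half of the other.

\begin{lemma}\label{lcontr}
If $\bc$ is a contraction of $\ba$ and $\bb$, and $\bb$ is not constant, then
$$
\Theta(\bc)\le2\,\Theta(\ba)\,\Theta(\bb)\,\jb{\Omega(\bb)}^{1-\vt}.
$$
\end{lemma}

\begin{proof}
If $\Lambda(\bc)\le\Lambda(\bb)$, then $\Theta(\bc)\le\Lambda(\bb)^{1-\vt}\le\Theta(\bb)\jb{\Omega(\bb)}^{1-\vt}$. Otherwise a longest entry of $\bc$ is longer than all entries of $\bb$, so it belongs to $\ba$. The tuple $\ba$ also contains an entry of $\bb$. So $\ba$ is not constant and $\Lambda(\ba)\ge\Lambda(\bc)$. It remains to note that $\Omega(\bc)=\Omega(\ba)+\Omega(\bb)$ implies $\jb{\Omega(\ba)}\le2\jb{\Omega(\bb)}\jb{\Omega(\bc)}$.
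\end{proof}

\begin{proof}[Proof of Proposition~\ref{pnf}]
We write polynomials of order $q$ as $f=\sum f_\bj z^\bj$, with coefficients symmetric in each half of $\bj$, and put $|f|_*=\sup\Theta(\bj)|f_\bj|$. By \eqref{adm}, $|H_4|_*\le C$. Let $L=2^{1/\vt}$.

\emph{The formal construction.} Put $f_2=H_4$. Suppose that after the steps $2,\dots,n-1$ the Hamiltonian is $H_2+f_n$, where $f_n=\sum_{q\ge2}f_n^{(q)}$ and $f_n^{(q)}$ has order $q$. Let $\tilde f$ be the part of $f_n^{(n)}$ with $|\Omega(\bj)|\ge c_*L^{n-2}$, and put
$$
\chi_n=i\sum\frac{\tilde f_\bj}{\Omega(\bj)}\,z^\bj .
$$
This polynomial is real, it involves no constant tuples, and $\{H_2,\chi_n\}=-\tilde f$. Its coefficients satisfy
\begin{equation}\label{chin}
\Theta(\bj)\jb{\Omega(\bj)}^{1-\vt}|\chi_{n,\bj}|\le c_*^{-1}2^{2-n}|f_n^{(n)}|_* .
\end{equation}
Define $f_{n+1}$ by $H_2+f_{n+1}=e^{\ad_{\chi_n}}(H_2+f_n)$. This step removes $\tilde f$ and changes no other term of order at most $n$.

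\emph{Bounds for the coefficients.} In a contraction, the deleted entry is determined by the remaining entries of either tuple. So Lemma~\ref{lcontr} and \eqref{chin} give, for $f$ of order $q$,
$$
|\{f,\chi_n\}|_*\le q\,t_n|f|_*,\qquad t_n=16\,n2^{-n}c_*^{-1}|f_n^{(n)}|_* ,
$$
and the bracket has order $q+n-1$. Let $F_n(x)=\sum_q|f_n^{(q)}|_*x^q$. The coefficients of $f_n-\tilde f/(l+1)$ are no larger in modulus than those of $f_n$. Hence, by \eqref{lie}, $F_{n+1}$ is majorised by $\exp(t_nx^n\partial_x)F_n$, which is the composition of $F_n$ with the time-one map of $\dot x=t_nx^n$.

Take a small $x_2>0$ and put $x_{n+1}=x_n-t_nx_n^n$. As long as $x_{n+1}>0$, the time-one map sends $x_{n+1}$ into $(0,x_n]$. Thus $F_{n+1}(x_{n+1})\le F_n(x_n)\le Cx_2^2$. Since $t_nx_n^n\le Cn2^{-n}F_n(x_n)$, induction shows that $x_n\ge x_2/2$ for all $n$, if $x_2$ is small. Therefore
$$
|f_n^{(q)}|_*\le C^q\qquad\text{for all }n,q .
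$$
The series $f_n$ converge order by order to $-\frac\sigma2\sum I_j^2+R$. Here $R_\bj=0$ unless $|\Omega(\bj)|<L^{q-2}$, so any fixed power of $\jb{\Omega(\bj)}$ can be absorbed in $C^q$. This gives \eqref{Rbound}.

\emph{The transformation.} By \eqref{chin}, $|\chi_{n,\bj}|\le C^nN(\bj)^{-\Gamma}$. As $s>d$, convolution is bounded for the norm $\|\cdot\|$, and $\|z\|_{\ell^1}\le C\|z\|$. So the vector field $X_n$ of $\chi_n$ satisfies
$$
|X_{n,j}(z)|\le C^n\jb j^{-s-\Gamma}\|z\|^{2n-1},\qquad\|X_n(z)\|_{\ell^1}\le C^n\|z\|_{\ell^1}^{2n-1}.
$$
These are bounds for multilinear maps, so they also hold with $z$ and $\bar z$ independent. On the ball $\|z\|<2\eps_0$ they give Lipschitz constants at most $(C\eps_0^2)^{n-1}$ in both norms. Let $\psi_n$ be the time-one map of $X_n$. For small $\eps_0$ the maps $\psi_2\circ\dots\circ\psi_n$ converge uniformly on the complexified ball of radius $\eps_0$. The limit $\Psi$ is symplectic, commutes with $z\mapsto e^{i\phi}z$ and satisfies \eqref{Psi}, and $\Psi-\mathrm{id}$ is $\frac12$-Lipschitz. The Taylor series of $\cH\circ\Psi$ is the limit of $H_2+f_n$.
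\end{proof}

\section{The normal form. II: summability}

\subsection{Nearly resonant tuples}

\begin{lemma}\label{lfour}
There is $c_2>0$ with the following property. Let $\bj$ be a reduced tuple of order $n\ge2$ with $N(\bj)=N$ and $|\Omega(\bj)|\le c_2N$. Let $x$ and $x'$ be longest entries of its two halves. Then $\jb x,\jb{x'}\ge N/(Cn)$, and two further entries $v,v'$ satisfy $\jb v,\jb{v'}\ge N^{G/\alpha}/(Cn)$.
\end{lemma}

\begin{proof}
We may assume that $\jb x=N$ and that $x$ is in the first half. For small $c_2$ the sum of $\lambda$ over the second half is at least $\lambda_x/2$. This gives the bound for $x'$.

Among the other $2n-2$ entries let $v$ be the longest and $v'$ the next. If $v$ is in the first half, consider the tuple $\bb=(x,v;\,x',x+v-x')$. If $v$ is in the second half, consider $\bb=(x,x'+v-x;\,x',v)$. In both cases $\bb$ is reduced. Its new entry is a signed sum of the entries of $\bj$ other than $x,x',v$, so it has length at most $2n|v'|$. By \eqref{adm},
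$$
c_*N^G\le|\Omega(\bb)|\le|\Omega(\bj)|+C(n\jb{v'})^\alpha .
$$
The claim follows if $c_2\le c_*/2$.
\end{proof}

\begin{lemma}\label{lcount}
For $n\ge2$,
$$
\Sigma_n:=\sum_{\substack{\bj\text{ reduced}\\ \text{of order }n}}\Big(N(\bj)^{2\beta-\Gamma}\jb{\Omega(\bj)}^{-2\beta}\prod_a\jb{j_a}^{-s}\jb{l_a}^{-s}\Big)^p\le C^n .
$$
\end{lemma}

\begin{proof}
Since $\sum_j\jb j^{-sp}<\infty$, the tuples with $|\Omega|>c_2N$ contribute at most $C^n$. Consider the others with $X\le N(\bj)<2X$, where $X$ is a power of $2$. There are at most $(2n)^4$ choices for the places of the entries $x,x',v,v'$ of Lemma~\ref{lfour}.

Fix all entries except $x$ and $x'$. Then $l=x-x'$ is fixed, and $l\ne0$. For two different values $x$ and $\tilde x$, the values of $\Omega(\bj)$ differ by $\Omega(x,\tilde x-l;\,\tilde x,x-l)$. This tuple is reduced, so the values are $c_*$-separated. Hence the sum of $\jb\Omega^{-2\beta p}$ over $x$ is bounded.

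There are at most $CX^{2d}$ choices of $v,v'$, and the remaining entries contribute a factor $C^n$. By Lemma~\ref{lfour}, the total for the given $X$ is at most
$$
C^nX^{(2\beta-\Gamma-2s-2sG/\alpha)p+2d}.
$$
The exponent is negative by \eqref{ineq}, so we can sum over $X$.
\end{proof}

\subsection{The norm of the remainder}

\begin{proposition}\label{psum}
For small $\eps$ the series $P(z)=\eps^{-4}R(\eps z)$ satisfies $\tn P\le C\eps^2$.
\end{proposition}

\begin{proof}
Let $\mathsf M(m)=|m|!/\prod m_j!$. A monomial $z^kI^m$ of $R$ has order $q=|m|+|k|/2\ge3$. It comes from
$$
\mathsf M(m+k^+)\mathsf M(m+k^-)\le4^q\,\mathsf M(m)^2\,\mathsf M(k^+)\mathsf M(k^-)
$$
tuples, all with $\Omega=k\cdot\lambda$. The constant tuples have $k=0$. They contribute to $|P|_0$ at most $\sum_{q\ge3}\eps^{2q-4}C^q\sum_j\jb j^{2\beta-2sq}\le C\eps^2$.

For the other tuples, let $x_1\ge x_2$ be the two largest values of $\jb j$ on the list of $(0,m)$, missing values being $1$. Put $N=N(k)$. Then $W(k,m)=\max(N,x_1)^\beta\max(N,x_2)^\beta$ and $\Lambda^{1-\vt}=\max(N,x_1)^\Gamma$, so
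$$
W(k,m)\Lambda^{\vt-1}\le N^{2\beta-\Gamma}(x_1x_2)^{\beta-\Gamma/2}.
$$
Removing two entries from $m$ divides $\mathsf M(m)$ by at most $|m|^2$. Bounding a sum of squares by the square of the sum, we get for $l\ge2$
$$
\sum_{|m|=l}\mathsf M(m)^2a^m(x_1x_2)^{\beta-\Gamma/2}\le l^4\Big(\sum_j\jb j^{4\vt-\Gamma/2}\Big)^2\Big(\sum_j\jb j^{-s}\Big)^{2l-4}\le C^l,
$$
by \eqref{ineq}. The bound $C^l$ also holds for $l=0,1$. With \eqref{Rbound} this gives $|P|_0\le C\eps^2$ and, for $|k|=2n>0$,
$$
|P|_k\le(C\eps^2)^{\max(1,n-2)}\,\mathsf M(k^+)\mathsf M(k^-)\,N(k)^{2\beta-\Gamma}\jb{k\cdot\lambda}^{-2\beta}\prod_j\jb j^{-s|k_j|}.
$$
The integer $\mathsf M(k^+)\mathsf M(k^-)$ is at least its own $p$-th power, and it counts the reduced tuples with $z^\bj=z^k$. There are no reduced tuples of order $1$. So by Lemma~\ref{lcount},
$$
\tn P^p\le(C\eps^2)^p+\sum_{n\ge2}(C\eps^2)^{p\max(1,n-2)}\,\Sigma_n\le C\eps^{2p}.\qedhere
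$$
\end{proof}

\bigskip
\centerline{PART III. A KAM THEOREM UNIFORM IN THE DIMENSION}

\section{Statement of the theorem}

We return to the general exponents of Section~\ref{snorms}. On $B=\{z\in\C^\cJ:I_j\le a_j\text{ for all }j\}$ consider the Hamiltonian
\begin{equation}\label{ham}
h_0+P,\qquad h_0=\omega^0\cdot I-\frac\sigma2\sum I_j^2 .
\end{equation}
Here $\omega^0\in\R^\cJ$ is arbitrary, and $P$ is a real power series invariant under $z\mapsto e^{i\phi}z$. Let $\PP$ be the probability measure on $B$ with density proportional to $\exp(-\sum\tau_jI_j)$. We write $\mathbf1=(1,\dots,1)$.

\begin{theorem}\label{tkam}
Let $\eta_0$ be sufficiently small, depending only on $\alpha,\beta,s,p$. Assume that
$$
\tn P\le\eta_0^3,\qquad0\le\tau_j\le\eta_0^{-c_1}\jb j^\alpha .
$$
Then there is a Borel set $K\subset B$ with $\PP(K)\ge1-\eta_0^{c_1/2}$ such that for every $z\in K$ there exist a continuous map $V:\T^\cJ\to B$ and vectors $\omega\in\R^\cJ$, $\zeta\in\C^\cJ$ with the following properties.

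(i) $V(0)=z$ and $V(\theta+\phi\mathbf1)=e^{i\phi}V(\theta)$. Every curve $V(\theta-t\omega)$ is a trajectory of \eqref{ham}.

(ii) $|V_j(\theta)-\zeta_je^{i\theta_j}|\le\frac17|\zeta_j|$, and $\sum_j\jb j^\alpha\osc|V_j|^2\le\eta_0^{c_0}$.

(iii) $|\omega_j-\omega^0_j|\le2$, and $|k\cdot\omega|\ge\varrho_k$ for all $k\in\Z^\cJ\setminus\{0\}$.

(iv) The Fourier coefficients of $V_j$ satisfy $\sum_{N(k)+|k|\ge X}|\hat V_j(k)|\le\jb j^{2\beta}\varpi(X)$ for $X\ge1$, where $\varpi(X)\to0$ as $X\to\infty$.

The numbers $\varrho_k>0$ and the function $\varpi$ do not depend on $\cJ$, $\omega^0$, $P$, $\tau$ or $z$.
\end{theorem}

\section{Proof of the theorem}

\subsection{Boxes}
A \emph{box of level $\nu$} is a product $Q=\prod_{j\in\cJ}Q_j$ of open intervals $Q_j\subset(0,a_j)$, together with a centre $\xi$ of level $\nu$, such that
$$
Q_j\subset(\xi_j,\xi_j+\ell_{\nu,j}),\qquad|Q_j|\ge\ell_{\nu,j}/4 .
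$$
We identify $Q$ with $\{z:I(z)\in Q\}$. Under $\PP(\,\cdot\,|Q)$ the actions are independent. The density of $I_j$ is at most
\begin{equation}\label{dens}
|Q_j|^{-1}+\tau_j\le5\,w_\nu(j)/\eta_\nu ,
\end{equation}
by Lemma~\ref{lw} and because $\tau_j\le\eta_\nu^{-c_1}J_\nu^\alpha w_\nu(j)$.

At each level we construct a finite family of disjoint boxes. Each box $Q$ will carry an injective symplectic map $\Phi_Q:Q\to B$, commuting with $z\mapsto e^{i\phi}z$, such that
\begin{equation}\label{ind}
(h_0+P)\circ\Phi_Q=h_Q+P_Q,\qquad h_Q=h_0+Z_Q(y),\qquad S_{r_\nu}(Z_Q)\le\sum_{\mu<\nu}\ka_\mu^7\le\frac12 .
\end{equation}
The series $Z_Q$ and $P_Q$ will be real and invariant under $z\mapsto e^{i\phi}z$. We put
$$
e(Q)=\eta_\nu^{-2}\|P_Q\|_{r_\nu},
$$
and call $Q$ \emph{good} if $e(Q)\le\ka_\nu^{10}$.

At level $0$ we cut $(0,a_j)$, for each active $j$, into equal intervals of length between $\eta_0/2$ and $\eta_0$, with centres at their left ends. We take $\Phi_Q=\mathrm{id}$, $Z_Q=0$ and $P_Q=P$. Then $e(Q)\le\eta_0$.

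\subsection{Small divisors}
Fix a good box $Q$ of level $\nu$. We drop the indices $\nu$ and $Q$, and use primes for level $\nu+1$. If $j$ is active at level $\nu+1$, then $|Q_j|\ge\eta'$. Cut each such $Q_j$ into equal intervals of length between $\eta'/2$ and $\eta'$, with centres at their left ends. Up to a null set, this divides $Q$ into boxes of level $\nu+1$, which we call \emph{cells}. Lemma~\ref{lchange} applies to their centres.

Let $\xi'$ be the centre of a cell, and let $\jb j\le J'$. Then $w'(j)=1$ and $\ell'_j=\eta'$. In the expansion around $\xi'$,
$$
\partial_jh-\partial_jh(\xi')=-\sigma y'_j+\sum_{|m|\ge2}m_jZ_m(y')^m/y'_j .
$$
From $S'_r(Z)\le1/2$ and the left inequality in \eqref{S} we get
\begin{equation}\label{freq}
|\partial_jh-\partial_jh(\xi')|'_{0,r-\delta}\le\tfrac12A\eta',\qquad A=C/\delta\ge4 .
\end{equation}

Let $k\ne0$ and $N(k)\le J'$. We call $k$ \emph{resonant} for the cell if $|k\cdot\nabla h(\xi')|<A|k|\eta'$, and \emph{non-resonant} otherwise. Vectors with $N(k)>J'$ are called \emph{remote}.

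\begin{lemma}\label{lres}
If $k\ne0$ and $N(k)\le J'$, the cells for which $k$ is resonant have total measure at most $C\delta^{-1}\ka|k|\,\PP(Q)$.
\end{lemma}

\begin{proof}
By \eqref{freq}, $|k\cdot\nabla h|<2A|k|\eta'$ on these cells. Choose $j$ with $|k_j|$ maximal. Since $S_r(Z)\le1/2$ and $\hat w\ge1$, on $Q$ we have
$$
|\partial_j(k\cdot\nabla h)|\ge|k_j|\Big(1-\sum_{j'}|\partial_j\partial_{j'}Z|\Big)\ge\frac12 .
$$
So, the other actions being fixed, $I_j$ is confined to an interval of length $8A|k|\eta'$. By Lemma~\ref{lw}, $j$ is active at level $\nu$. The conditional density of $I_j$ is therefore at most $4/\eta+\eta_0^{-c_1}(J')^\alpha\le5/\eta$.
\end{proof}

\subsection{The homological equation and one step}
On a given cell let $\tilde P$ be the sum of the terms $z^kP_k$ with $k$ non-resonant, and put
$$
\chi=i\sum_{k\text{ non-resonant}}\frac{z^kP_k}{k\cdot\nabla h}.
$$
Then $\chi$ is real and $\{h,\chi\}=-\tilde P$. By \eqref{freq} and \eqref{mult}, the Neumann series gives $|(k\cdot\nabla h)^{-1}|'_{0,r-\delta}\le1/\eta'$. Hence
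\begin{equation}\label{chi}
\|\chi\|'_{r-\delta}\le\|P\|_r/\eta'\le\ka^8\eta' .
\end{equation}
By Lemma~\ref{lbr}, for every series $f$,
\begin{equation}\label{ad}
\frac1{l!}\|\ad_\chi^lf\|'_{r'}\le\ka^{7l}\|f\|'_r .
\end{equation}

Let $D'$ be the domain $D$ of the centre $\xi'$, and put $t_j=\sum_k|k_j|\sup_{D'}|z^k\chi_k|$. By \eqref{sup1} and \eqref{chi},
\begin{equation}\label{t}
\sum_jw'(j)t_j\le C\ka^8\eta',\qquad\text{so}\qquad t_j\le C\ka^8\ell'_j,\qquad\sum_j\jb j^\alpha t_j\le C\ka^8(\eta')^{c_0}.
\end{equation}
Along the flow of $\chi$ in $D'$ we have, using \eqref{sup2},
\begin{equation}\label{speed}
|\dot I_j|\le t_j,\qquad|\dot z_j/z_j|\le t_j/I_j+\ka^7 .
\end{equation}

Remove a segment of length $10t_j$ from both ends of the $j$-th side of the cell, for every $j$. Call the result $Q'$, and keep the centre $\xi'$. By \eqref{dens} and \eqref{t}, this removes at most a fraction $C\ka^8$ of the measure of the cell. An active side keeps a length at least $\eta'/4$. An inactive side has lost at most $Ca_j\sum\ka_\mu^8$ since level $0$. So $Q'$ is a box of level $\nu+1$.

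By \eqref{speed}, trajectories of $\chi$ starting in $Q'$ stay in the cell for $0\le t\le1$. Let $\varphi$ be the time-one map, and put $\Phi_{Q'}=\Phi_Q\circ\varphi$. \emph{The sets $\Phi_{Q'}(Q')$ coming from different cells are disjoint subsets of $\Phi_Q(Q)$.}

By Taylor's formula and \eqref{ad}, composition with $\varphi$ is given on $Q'$ by the Lie series. So, by \eqref{lie}, the identity in \eqref{ind} holds for $Q'$ with $Z_{Q'}=Z+P_0$ and
\begin{equation}\label{newP}
P_{Q'}=\sum_{k\text{ resonant}}z^kP_k+\sum_{k\text{ remote}}z^kP_k+\sum_{l\ge1}\frac1{l!}\ad_\chi^l\Big(P-\frac{\tilde P}{l+1}\Big).
\end{equation}
Here $P_0$ is the term of $P$ with $k=0$. By \eqref{S} and \eqref{sup2},
\begin{equation}\label{P0}
S'_{r'}(P_0)\le C\delta^{-2}\|P\|_r/(\eta')^2\le\ka^7,\qquad\sup_Q|\partial_jP_0|\le\ka^8\eta' .
\end{equation}
Thus all of \eqref{ind} holds for $Q'$. The box $Q'$ need not be good, but it is so on average.

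\begin{lemma}\label{lmean}
Summing over the cells of a good box $Q$, we have
$$
\sum\PP(Q')\,e(Q')^p\le\ka^{c_0/2}\,\PP(Q)\,e(Q)^p .
$$
\end{lemma}

\begin{proof}
By \eqref{newP}, Lemma~\ref{lchange} and \eqref{ad},
$$
(\|P_{Q'}\|'_{r'})^p\le\sum_{k\text{ resonant}}(r'/r)^{p|k|/2}|P|_{k,r}^p+\big(\ka^{2p+c_0}+C\ka^{7p}\big)\|P\|_r^p .
$$
Multiply by $\PP(Q')$ and sum over the cells. For the first term use Lemma~\ref{lres} and $|k|(r'/r)^{p|k|/2}\le C/\delta$. After division by $(\eta')^{2p}$ we obtain
$$
\sum\PP(Q')e(Q')^p\le\big(C\delta^{-2}\ka^{1-2p}+\ka^{c_0}+C\ka^{5p}\big)\,\PP(Q)e(Q)^p .
$$
The factor in brackets is at most $C\delta^{-2}\ka^{c_0}\le\ka^{c_0/2}$.
\end{proof}

\subsection{The induction}
Fix a sequence $k^{(0)},k^{(1)},\dots$, with repetitions allowed, that runs through all nonzero finitely supported integer vectors on $\Z^d$ and satisfies $N(k^{(\nu)}),|k^{(\nu)}|\le\nu+1$. Note that $\nu+1\le J_{\nu+1}$.

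The family of level $\nu+1$ consists of the boxes $Q'$ obtained from the cells of the good boxes of level $\nu$, with one exception: if $\supp k^{(\nu)}\subset\cJ$, we discard the cells for which $k^{(\nu)}$ is resonant.

At level $0$ we have $\sum\PP(Q)e(Q)^p\le\eta_0^p\le\eta_0^{c_0/2}$. By Lemma~\ref{lmean}, the same sum at level $\nu$ is at most $\eta_\nu^{c_0/2}=\ka_\nu^{10}$. By Markov's inequality, the boxes of level $\nu$ that are not good have total measure at most $\ka_\nu^5$. Trimming the cells costs at most $C\ka_\nu^8$. The discarded cells cost at most $C(\nu+1)\ka_\nu/\delta_\nu$, by Lemma~\ref{lres}. So at every level the good boxes have total measure at least $1-\ka_0^{3/4}$.

Let $Q$ be a box of level $\nu$ in the family, and let $\bar t_j$ be the sum of the numbers $t_j$ over the $\nu$ steps that led to $Q$. By \eqref{t} and \eqref{speed},
\begin{equation}\label{move}
|I_j\circ\Phi_Q-I_j|\le\bar t_j,\qquad\sum_j\jb j^\alpha\bar t_j\le\tfrac12\eta_0^{c_0}.
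\end{equation}
The left end of $Q_j$ is at least $10\bar t_j$. Hence $I_j>9\bar t_j$ along the chain of trajectories leading from $\zeta\in Q$ to $\Phi_Q(\zeta)$. By \eqref{speed}, $\log z_j$ changes along this chain by at most $\frac19+\sum\ka_\mu^7\le\frac18$. Therefore
\begin{equation}\label{rel}
|\Phi_Q(\zeta)_j-\zeta_j|\le\tfrac17|\zeta_j|\qquad\text{for }\zeta\in Q.
\end{equation}

Let $K_\nu$ be the union of the sets $\Phi_Q(Q)$ over the good boxes of level $\nu$. This union is disjoint, and the open sets $K_\nu$ decrease. Since $\Phi_Q$ preserves Lebesgue measure, \eqref{move} gives $\PP(\Phi_Q(Q))\ge\exp(-\eta_0^{c_0-c_1})\PP(Q)$. So $K=\bigcap K_\nu$ satisfies $\PP(K)\ge1-\ka_0^{1/2}=1-\eta_0^{c_1/2}$.

\subsection{The limit}
Let $z\in K$. There are nested good boxes $Q^\nu$ and points $\zeta^\nu\in Q^\nu$ with $z=\Phi_{Q^\nu}(\zeta^\nu)$. Put
$$
V^\nu(\theta)=\Phi_{Q^\nu}\big((e^{i\theta_j}\zeta^\nu_j)_j\big),\qquad\omega^{(\nu)}=\nabla h_{Q^\nu}(I(\zeta^\nu)).
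$$
Fix $j$ and let $Y^\nu=z_j\circ\Phi_{Q^\nu}$. The series $Y^0=z_j$ has norm at most $C\jb j^{2\beta}$. By \eqref{ad}, each step multiplies the $p$-th power of the norm by at most $1+C\ka_\nu^{7p}$. So, in the norms of the respective levels,
$$
\|Y^\nu\|_{r_\nu}\le C\jb j^{2\beta},\qquad\|Y^{\nu+1}-Y^\nu\|_{r_{\nu+1}}\le C\ka_\nu^7\jb j^{2\beta}.
$$
Write $Y^\nu$ as a telescopic sum and apply \eqref{sup1} to each term at its own level. This shows that $V^\nu$ satisfies (iv) with
$$
\varpi(X)=C\sum_{\mu\ge0}\ka_{\mu-1}^7\sup_{N(k)+|k|\ge X}(3/4)^{|k|/2}\min(1,J_\mu/N(k))^{2\beta},\qquad\ka_{-1}:=1 .
$$
By dominated convergence, $\varpi(X)\to0$.

By \eqref{P0}, $|\omega^{(\nu)}_j-\omega^0_j|\le2$. Suppose that $k=k^{(\mu)}$ is supported in $\cJ$ and that $\nu>\mu$. Then $k$ is non-resonant for the cell containing $Q^{\mu+1}$, so $|k\cdot\nabla h_{Q^\mu}|\ge2|k|\eta_{\mu+1}$ on that cell, by \eqref{freq}. By \eqref{P0}, all further corrections to each frequency add up to at most $\eta_{\mu+1}$. So $|k\cdot\omega^{(\nu)}|\ge\eta_{\mu+1}$. We let $\varrho_k=\eta_{\mu+1}$ for the first $\mu$ with $k^{(\mu)}=k$.

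By (iv) the maps $V^\nu$ are equicontinuous. Along a subsequence, $(V^\nu,\omega^{(\nu)},\zeta^\nu)$ converges uniformly to some $(V,\omega,\zeta)$. The first two assertions of (i), as well as (iii) and (iv), pass to the limit, and (ii) follows from \eqref{rel} and \eqref{move}.

Finally, the derivative of $V_j^\nu(\theta-t\omega^{(\nu)})$ in $t$ is the value of
$$
\{Y^\nu,h_{Q^\nu}\}=\{z_j,h_0+P\}\circ\Phi_{Q^\nu}-\{Y^\nu,P_{Q^\nu}\},
$$
where $P$ is again the original perturbation. By Lemma~\ref{lbr} the last term is at most $C\jb j^{2\beta}\eta_\nu\delta_\nu^{-2}$, which tends to $0$. So $V(\theta-t\omega)$ is a trajectory of \eqref{ham}. Theorem~\ref{tkam} is proved. \qed

\bigskip
\centerline{PART IV. TYPICAL SOLUTIONS}

\section{Proofs of Theorems \ref{t1} and \ref{t2}}

The first assertion of Theorem~\ref{t1} is Proposition~\ref{pae}. Let $g$ be admissible. Take the exponents \eqref{exps}, and put $c=c_1/5$ and $\eta_0=\eps^{1/2}$. Let $\eps$ be small and $T\ge\eps^{2+c}$.

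\subsection{Galerkin approximations}
Let $\cJ=\{|j|\le n\}$, and let $\gamma_T^n$ and $B_\eps^n=\eps B$ be the projections of $\gamma_T$ and $B_\eps$ to $\C^\cJ$. By Propositions~\ref{pnf} and~\ref{psum}, the Hamiltonian $\eps^{-4}\cH(\Psi(\eps z))$ has the form \eqref{ham}, with $\omega^0=\eps^{-2}\lambda$ and $\tn P\le C\eps^2\le\eta_0^3$. If $z(t)$ is one of its trajectories, then $\Psi(\eps z(\eps^2t))$ is a trajectory of $\cH$ on $\C^\cJ$.

The measure $\gamma_T^n$, conditioned on $B_\eps^n$ and rescaled, is the measure $\PP$ with
$$
\tau_j=\eps^2\lambda_j/T\le C\eps^{-c}\jb j^\alpha\le\eta_0^{-c_1}\jb j^\alpha .
$$
So Theorem~\ref{tkam} gives a set $K$. Let $K'$ be the part of $K$ where
\begin{equation}\label{margin}
\eta_0\jb j^{-2d}\le I_j/a_j\le1-\eta_0\jb j^{-2d}\qquad\text{for all }j\in\cJ .
\end{equation}
Then $\PP(K\setminus K')\le2\eta_0\sum\jb j^{-2d}(1+\tau_ja_j)\le C\eta_0^{1-c_1}$.

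Put $\cK_n=\Psi(\eps K')$. Since $\Gamma>2d$, \eqref{Psi} and \eqref{margin} show that $\cK_n\subset B_\eps^n$. By \eqref{Psi} we also have
\begin{equation}\label{energy}
\sum_j\lambda_j\sup_{B^n_\eps}|I_j\circ\Psi-I_j|\le C\eps^4 .
\end{equation}
As $\Psi$ preserves Lebesgue measure,
\begin{equation}\label{Kn}
\gamma_T^n(\cK_n)\ge e^{-C\eps^4/T}\,\PP(K')\,\gamma_T^n(B_\eps^n)\ge(1-\eps^c)\,\gamma_T^n(B_\eps^n).
\end{equation}

Every point of $\cK_n$ equals $U^n(0)$, where $U^n=\Psi(\eps V)$ and $V$ is given by Theorem~\ref{tkam}. Put $\omega^n=\eps^2\omega$ and $\zeta^n=\eps\zeta$. By \eqref{margin} and (ii),
$$
|\zeta_j^n|\ge\tfrac78\,\eps\,\eta_0^{1/2}\jb j^{-s-d}.
$$
So (ii), \eqref{Psi} and \eqref{energy} show that $U^n$ satisfies ii) of Definition~\ref{dtorus} for $j\in\cJ$, and also \eqref{frozen}.

\subsection{Proof of Theorem \ref{t1}}
Let $\cK$ be the set of those $u\in B_\eps$ whose projection belongs to $\cK_n$ for infinitely many $n$. The measure $\gamma_T$ and the set $B_\eps$ are products. So \eqref{Kn} and Fatou's lemma give $\gamma_T(\cK)\ge(1-\eps^c)\gamma_T(B_\eps)$.

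Let $u\in\cK$, and regard the corresponding $U^n$ as maps from $\T^{\Z^d}$ to $B_{2\eps}$. This set is compact in $\ell^1$ and in $H^d$, and on it both topologies coincide with the product topology. By (iv) and the Lipschitz bound for $\Psi$, the maps $U^n$ are equicontinuous. So along a subsequence $U^n\to U$ uniformly, and $\omega^n\to\tilde\omega$, $\zeta^n\to\zeta$ coordinatewise.

In the limit, $U(0)=u$, all $\zeta_j$ are nonzero, and \eqref{frozen} and ii) of Definition~\ref{dtorus} hold. By (iii), the numbers $\tilde\omega_j$ are rationally independent. The nonlinearity is continuous on $\ell^1$. So we may pass to the limit in the integral form of each coordinate equation, and every curve $U(\theta-t\tilde\omega)$ is a solution for the full Hamiltonian $\cH$.

The orbits $\theta-t\tilde\omega$ are dense, so the mass $M$ is constant on the image of $U$. Since $U(\theta+\phi\mathbf1)=e^{i\phi}U(\theta)$, the remark after \eqref{gauged} shows that $U(\theta-t\omega)$ solves \eqref{nls} for $\omega_j=\tilde\omega_j+2\sigma M-1$. This gives i) and iii) of Definition~\ref{dtorus}.

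It remains to prove that $U$ is injective. Let $U(\theta)=U(\theta')$. Solutions in $\ell^1$ are unique and the orbits are dense, so $U$ is invariant under translation by $\theta'-\theta$. By ii), the coefficient of $e^{i\theta_j}$ in the Fourier series of $U_j$ is not zero. Hence $\theta_j=\theta'_j$ for every $j$. \qed

\subsection{Proof of Theorem \ref{t2}}
i) Given $T$, apply Theorem~\ref{t1} with a small $\eps$. The density of $\mu_T$ with respect to $\gamma_T$ is positive, so $\mu_T(\cK)>0$. Let $\mathcal X$ be the set of data in $H^d$ whose solution is global and satisfies $\sum_j\osc_tE_j<\infty$. It is an invariant Borel set, and it contains $\cK$. So for a set of values of $(M,\Pi)$ of positive probability, the conditioned measure $\mu'$ satisfies $\mu'(\mathcal X)>0$.

Let $F\subset\Z^d$ consist of $0$ and the $d$ basis vectors, and let $\pi$ be the law of $(I_j)_{j\notin F}$ under $\gamma_T$. When these actions are fixed, $(M,\Pi)$ is an invertible affine function of $(I_j)_{j\in F}$. Hence the joint law of $(M,\Pi)$ and $(I_j)_{j\notin F}$ is absolutely continuous with respect to the product of Lebesgue measure and $\pi$. This holds under $\gamma_T$, and therefore under $\mu_T$. So, for almost every value of $(M,\Pi)$, the law of $(I_j)_{j\notin F}$ under $\mu'$ is absolutely continuous with respect to $\pi$.

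Suppose that $\mu'$ has both properties and is ergodic. Then $\mu'(\mathcal X)=1$, and the invariant functions $\sup_tE_j$ are almost surely equal to constants $\bar E_j$. Thus $E_j-\bar E_j\to0$ as $|j|\to\infty$, $\mu'$-almost surely. But under $\pi$ the events $|E_j-\bar E_j|\le T$ are independent, and each has probability at most $1-e^{-2}$. So the event $E_j-\bar E_j\to0$ has $\pi$-measure zero. This is a contradiction.

ii) Define $\eps$ by $T=\eps^{2+c}$. For small $T$,
$$
1-\gamma_T(B_\eps)\le\sum_j\exp\big(-C^{-1}\eps^{-c}\jb j^{2\vt}\big)\le\eps^c .
$$
By Jensen's inequality $\mathcal Z_T\ge e^{-CT}$, so $\mu_T\le2\gamma_T$. Hence $\mu_T(\cK)\ge1-4\eps^c$. On $\cK$ the sum in ii) is at most $\eps^{2+2c}=\eps^cT$, by \eqref{frozen}. Any positive $c'<c/(2+c)$ will do. \qed

\appendix

\section{A resonance present on every torus}

For $v\in\Z^d\setminus\{0\}$ the tuple $\bj=(v,v,-2v;\,-v,-v,2v)$ is reduced, and $\Omega(\bj)=0$ for every $g$. Suppose that $\cJ$ contains the points $av$, $|a|\le3$. The coefficient of $z^\bj$ in the normal form comes from the bracket of the reduced part of $H_4$ with $\chi_2$. It is a nonzero multiple of $\sum1/\Omega(\bb)$, where $\bb$ runs over the nine tuples of order $2$ determined by two entries of the first half of $\bj$ and one entry of the second. This sum equals
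$$
(v\cdot gv)^{-\alpha/2}\Big(\frac4{2^\alpha}-\frac1{2^\alpha-2}-\frac4{3^\alpha-1}\Big).
$$
It vanishes for $\alpha=2$, in agreement with the integrability of the one-dimensional cubic NLS, and it is positive for $\alpha\ge4$. So the normal form of \eqref{nls} is not a function of the actions for any admissible metric. The divisor of this monomial comes entirely from the nonlinear corrections to the frequencies.

\end{document}
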